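\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{observation}{Observation}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\newcommand{\dd}{\mathrm{d}}

\title{Topological Invariance of Asymptotic Linking Numbers for Flows with Rest Points\footnote{MSC 37E45 37A05 37C15}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
The asymptotic linking number, which is a rotation number for pairs of orbits of a three-dimensional flow, is shown to be preserved by topological conjugacies. The result applies to singular as well as smooth invariant measures, provided the rest points form an isolated invariant set. In particular helicity is a topological invariant of divergence-free vector fields with non-degenerate zeros. This answers a question of Arnold for an open and dense set of fields; the answer was known for fields without zeros. The proof is elementary and rests on a Stokes theorem for the non-compact space of pairs of distinct points.
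\end{abstract}

\tableofcontents

\section{Introduction}
Poincar\'e's rotation number has many descendants. Schwartzman's asymptotic cycles \cite{Sch} record how the orbits of a flow travel through homology. Lessa's rotation vectors \cite{Les} record, on a manifold of non-positive curvature, which geodesic an orbit follows in the universal cover. On a closed manifold these objects share two features which account for much of their usefulness:
\begin{enumerate}
\item They are defined for almost every orbit of every invariant measure.
\item They belong to topological dynamics. For example, a conjugacy isotopic to the identity leaves them unchanged, even if it is merely continuous.
\end{enumerate}

The aim of \cite{Les}, and before it of \cite{BM}, was to measure behavior that homology does not see. Rotation vectors do this through the fundamental group, so they say nothing about flows on the three-sphere, or about orbits whose lifts do not escape. In dimension three what remains is the way orbits wind around each other. The corresponding object is Arnold's asymptotic linking number \cite{Arn}: one follows two orbits for a time $T$, closes them with short arcs, and divides their linking number by $T^2$. For a divergence-free vector field its mean value is the helicity.

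The first feature is well established for this object (see \cite{Arn}, \cite{CI}, \cite{Vog}, and the linking form on invariant measures of \cite{Ghy2}). The second is the subject of a question asked by Arnold in 1973 (see also \cite{AK} and \cite{Ghy1}): is helicity preserved by a volume preserving homeomorphism that conjugates two smooth flows? The difficulty lies in the closing arcs. A homeomorphism can twist a small transverse disk by an angle that grows arbitrarily fast near its center, and the error this causes is not integrable.

Gambaudo and Ghys \cite{GG} gave a positive answer for suspensions of diffeomorphisms of the disk, and M\"uller and Spaeth \cite{MS} treated a class of fields preserving a contact form. Recently Edtmair and Seyfaddini \cite{ES} answered the question for all fields without zeros. They use the $C^0$ symplectic topology of area preserving homeomorphisms, and they also extend helicity to topological flows without rest points, a problem we do not consider. Outside special classes of flows we know of no earlier result that allows rest points, or invariant measures other than a volume.

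In this work we allow both. Our main theorem says that the linking number of two invariant measures of a $C^1$ vector field is a topological invariant whenever the rest points form an isolated invariant set. This includes all divergence-free fields with non-degenerate zeros, which form an open and dense set, whereas fields without zeros are not dense. The theorem is stated in section \ref{statement} and proved in sections \ref{forms} to \ref{proof}.

In section \ref{consequences} we deduce the invariance of helicity, and of the asymptotic linking number of almost every individual pair of orbits. In section \ref{nonisolated} we remove the hypothesis on the rest points for the part of the volume that has a positive Lyapunov exponent. We do not settle Arnold's question for every vector field. The case left open is described in that section, and section \ref{examples} lists some examples.

The method is to regard a pair of invariant measures as an asymptotic cycle for an action of $\mathbb{R}^2$ on the space of pairs of distinct points. This space is not compact, and invariance amounts to showing that an exact form has integral zero whenever the integral converges absolutely. For a single transformation the analogous fact is classical: an integrable coboundary has mean zero. This is the mechanism behind \cite{GG}. For two commuting transformations it is false. The new point is that the primitive is uncontrolled only at those pairs of times when the two orbits are close, and this set is one-dimensional at large scale (section \ref{encounters}). The mass transport principle (see \cite{BLPS}) then reduces the problem to a single transformation (section \ref{divergence}). Our linking forms are of the kind used in \cite{Vog} and \cite{BC}. A known estimate for them is proved in an appendix.

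\section{Statement of the Main Theorem}
\label{statement}
Throughout, $M$ is a closed, connected, oriented three-manifold with a Riemannian distance $d$. We fix a $C^1$ vector field $X$ on $M$, with flow $\varphi^t$ and set of zeros $Z$. Invariant measures are finite Borel measures, and periodic orbits are non-constant.

An invariant measure $\mu$ is \emph{null-homologous} if its asymptotic cycle vanishes, that is, if $\int a(X)\,\dd\mu = 0$ for every closed $1$-form $a$. On a rational homology sphere this is automatic.

Two invariant measures $\mu,\nu$ \emph{have no common periodic orbit} if no periodic orbit has positive mass for both. In this case, for $\mu\otimes\nu$-almost every $(x,y)$ with $y \notin Z$, the point $x$ is not on the orbit of $y$. Indeed, the orbit of such a $y$ has $\mu$-measure zero unless it is one of countably many periodic orbits.

Let $\Delta \subset M\times M$ be the diagonal and $M^{(2)}$ its complement. The vector fields $X_1 = (X,0)$ and $X_2 = (0,X)$ commute, and for a $2$-form $\Omega$ we write
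\[\Omega^X = \Omega(X_1,X_2).\]
This function vanishes when either point is in $Z$. Integrals against $\mu\otimes\nu$ are taken over $M^{(2)}$. We call a form on $M \times M$ \emph{split} if it is a finite sum $\sum \pr_1^*a_i\wedge \pr_2^*b_i$ where all $a_i$ and $b_i$ are smooth closed forms on $M$.

\begin{definition}[Linking Form]
A linking form is a smooth $2$-form $\Omega$ on $M^{(2)}$ such that:
\begin{enumerate}
\item $\dd\Omega$ is the restriction of a split form.
\item For every $x \in M$ the integral of $\Omega$ over the sphere $\{x\}\times\partial B(x,s)$ tends to $1$ as $s \to 0$.
\end{enumerate}
\end{definition}

No bound near $\Delta$ is required. The standard examples are as follows. Since $M$ is parallelizable we may fix a positive orthonormal frame field. Let $4R$ be less than the injectivity radius. For $d(x,y) < 4R$ let $v(x,y) \in \mathbb{R}^3$ be the coordinates of $\exp_x^{-1}(y)$, and set $u = v/|v|$ off the diagonal. Let $\sigma$ be the standard area form on $S^2$ with total mass $1$. Let $\chi$ be a smooth function on $M\times M$ equal to $1$ where $d \le 2R$ and to $0$ where $d \ge 3R$.

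\begin{definition}[Gauss Form]
A Gauss form is a linking form of the type $\chi\, u^*\sigma + \Omega_0$, where $\Omega_0$ is smooth on $M\times M$.
\end{definition}

Gauss forms exist because $\dd\chi\wedge u^*\sigma$ is a smooth closed form on $M\times M$, and so is cohomologous to a split form by the K\"unneth theorem. The following is proved in the Appendix (compare with \cite{CI} and \cite{Ghy2}).

\begin{proposition}
\label{bound}
For each Gauss form $\Omega$ there is a constant $c$ such that, whenever $x$ is not on the orbit of $y$,
\[\int_0^1|\Omega^X(x,\varphi^ty)|\,\dd t \le c.\]
In particular $\Omega^X$ is $\mu\otimes\nu$-integrable if $\mu$ and $\nu$ are invariant measures with no common periodic orbit.
\end{proposition}

\begin{definition}[Linking Number]
Let $\mu,\nu$ be null-homologous invariant measures with no common periodic orbit, and let $\Omega$ be a Gauss form. The linking number of $\mu$ and $\nu$ is
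\[\lk_X(\mu,\nu) = \int \Omega^X\,\dd(\mu\otimes\nu).\]
\end{definition}

Our hypothesis on the rest points is the following.

\begin{definition}[Regular Measure]
An ergodic invariant measure $\nu$ is regular if $Z\cap\supp\nu$ has a neighborhood containing no entire orbit of $(\supp\nu)\setminus Z$. An invariant measure is regular if almost all of its ergodic components are.
\end{definition}

If $Z$ is an isolated invariant set then every invariant measure is regular. This is the case when $Z$ is empty or consists of hyperbolic zeros.

\begin{theorem}[Main Theorem]
\label{maintheorem}
Let $X$ and $Y$ be $C^1$ vector fields on closed, connected, oriented three-manifolds $M$ and $N$, with flows $\varphi^t$ and $\psi^t$. Let $h:M \to N$ be an orientation preserving homeomorphism such that $h\circ\varphi^t = \psi^t\circ h$ on a compact invariant set $K \subset M$.

Suppose $\mu$ and $\nu$ are null-homologous invariant measures supported in $K$, with no common periodic orbit, and that $\nu$ is regular. Then
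\[\lk_Y(h_*\mu,h_*\nu) = \lk_X(\mu,\nu),\]
whichever Gauss forms are used on the two sides.
\end{theorem}

Suppose $X$ preserves a smooth volume form $\vol$. The volume is null-homologous exactly when $\iota_X\vol = \dd\alpha$ for some $1$-form $\alpha$. In this case $X$ is called exact and its helicity is $\mathcal{H}(X) = \int_M\alpha\wedge\dd\alpha$.

\begin{corollary}[Invariance of Helicity]
\label{helicity}
Let $X$ and $Y$ be exact divergence-free $C^1$ vector fields whose flows are conjugate by a homeomorphism preserving volume and orientation. If the zeros of $X$ are non-degenerate, or more generally if the volume is a regular measure for $X$, then $\mathcal{H}(X) = \mathcal{H}(Y)$.
\end{corollary}

\section{Comparison of Linking Forms}
\label{forms}
In this section we show that two linking forms differ by an exact form, up to a term that does not affect linking numbers.

\begin{lemma}
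\label{comparison}
If $\Omega_1$ and $\Omega_2$ are linking forms then $\Omega_1 - \Omega_2 = \dd\beta + \Xi$, where $\beta$ is a smooth $1$-form on $M^{(2)}$, and $\Xi$ is a smooth $2$-form on $M\times M$ whose differential is split.
\end{lemma}
\begin{proof}
Let $D$ be the split form extending $\dd(\Omega_1-\Omega_2)$ and let $U = \{d < 4R\}$. The map $(\pr_1,v)$ identifies $U$ with the product of $M$ and a ball, so $U\setminus\Delta$ has the homotopy type of $M\times S^2$.

The form $D$ is exact on $U\setminus\Delta$, and $H^3(U) \to H^3(U\setminus\Delta)$ is injective. Hence $D = \dd\Xi_0$ for some smooth form $\Xi_0$ on $U$. The form $\Omega_1-\Omega_2-\Xi_0$ is closed on $U\setminus\Delta$, and its period on the factor $S^2$ is zero by the second condition in the definition of a linking form. By the K\"unneth theorem it equals $\pr_1^*b + \dd\beta_0$, for a closed $2$-form $b$ on $M$ and a smooth $1$-form $\beta_0$ on $U\setminus\Delta$.

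Set $\beta = \chi\beta_0$ and $\Xi = \Omega_1-\Omega_2-\dd\beta$. Near $\Delta$ one has $\Xi = \Xi_0+\pr_1^*b$, so $\Xi$ extends smoothly to $M\times M$, and $\dd\Xi = D$.
\end{proof}

\begin{lemma}
\label{smooth}
Let $\Xi$ be a smooth $2$-form on $M\times M$ whose differential is split. If $\mu$ and $\nu$ are null-homologous invariant measures then $\int\Xi^X\,\dd(\mu\otimes\nu) = 0$.
\end{lemma}
\begin{proof}
Define a smooth $1$-form $\eta$ on $M$ by
\[\eta_x(A) = \int\Xi_{(x,y)}\big((A,0),(0,X(y))\big)\,\dd\nu(y).\]
If $A,B$ are smooth vector fields on the first factor then
\[\dd\Xi(A,B,X_2) = A\,\Xi(B,X_2) - B\,\Xi(A,X_2) - \Xi([A,B],X_2) + X_2\,\Xi(A,B).\]
Integrate in $y$ against $\nu$. The left side gives zero because $\dd\Xi$ is split and $\nu$ is null-homologous. The last term gives zero because $\nu$ is invariant. The remaining terms give $\dd\eta(A,B)$. Hence $\eta$ is closed, and the integral in the statement is $\int\eta(X)\,\dd\mu = 0$.
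\end{proof}

\section{Close Encounters}
\label{encounters}
We now study the set of pairs of times at which two orbits are close. We regard $\mathbb{Z}^2$ as a graph with its nearest neighbor edges, and call the sets $\{i\}\times\mathbb{Z}$ columns.

\begin{definition}[Thin Set]
A subset of $\mathbb{Z}^2$ is thin if each of its connected components meets each column in a finite set.
\end{definition}

Fix a regular ergodic measure $\nu$ that is not concentrated on a rest point. Let $S$ be its support and $\Lambda = Z\cap S$. We collapse $\Lambda$ to a point by means of the pseudo-distance
\[\rho(p,q) = \min\{d(p,q),\ d(p,\Lambda)+d(\Lambda,q)\},\]
with $\rho = d$ if $\Lambda$ is empty. By the \emph{size} of a set we mean its diameter for $\rho$.

The next lemma says that there is a gap in the sizes of almost closed orbit segments. It is the only place where regularity is used.

\begin{lemma}
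\label{gap}
There exist $r > \delta > 0$ such that:
\begin{enumerate}
\item Every orbit in $S\setminus\Lambda$ has size greater than $2r$.
\item If an orbit segment in $S$ has size at most $2r$, and its endpoints are at distance at most $6\delta$, then it has size less than $r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose there are orbits $O_n \subset S\setminus\Lambda$ whose sizes tend to zero. A subsequence of points $p_n \in O_n$ converges to a point whose orbit has size zero, and this point must lie in $\Lambda$. Then the orbits $O_n$ enter and stay in arbitrarily small neighborhoods of $\Lambda$, contradicting regularity. So the first claim holds for some $r$.

If the second claim fails for every $\delta$, there are segments $\varphi^{[0,T_n]}y_n \subset S$ with sizes in $[r,2r]$ and $d(y_n,\varphi^{T_n}y_n) \to 0$. Each contains a point $\varphi^{t_n}y_n$ at distance at least $r/2$ from $\Lambda$. Passing to a subsequence, these points converge to some $p \notin \Lambda$, the numbers $t_n$ and $T_n-t_n$ have limits in $[0,+\infty]$, and the segments converge in the Hausdorff sense to a set $L \subset S$ with size in $[r,2r]$.

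If both limits are infinite then $L$ contains the orbit of $p$. Otherwise one endpoint, and therefore both, converge to a point $q$ on the orbit of $p$. If $T_n \to +\infty$ then $L$ contains both half-orbits of $q$. If $T_n \to T < +\infty$ then $\varphi^Tq = q$, and $T > 0$ because $L$ has positive size. In every case $L$ contains the entire orbit of $p$, contradicting the first claim.
\end{proof}

Choose $\tau > 0$ such that $d(p,\varphi^sp) < \delta$ for all $p \in M$ and $|s| \le \tau$.

\begin{lemma}
\label{thin}
For $\nu$-almost every $y$ and every $x \in M$ the following set is thin:
\[E = \{(i,j) \in \mathbb{Z}^2: d(\varphi^{i\tau}x,\varphi^{j\tau}y) < 3\delta\}.\]
\end{lemma}
\begin{proof}
Let $y \in S$, and write $y[j,j']$ for the segment of its orbit between the times $j\tau$ and $j'\tau$. We claim that if $(i,j)$ and $(i,j')$ are joined by a path in $E$ then $y[j,j']$ has size less than $r$. We use induction on the length of the path. The claim is clear for lengths $0$ and $1$.

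Suppose some interior vertex $(i,k)$ of the path is in column $i$. By induction $y[j,k]$ and $y[k,j']$ have size less than $r$, so $y[j,j']$ has size less than $2r$. Its endpoints are both within $3\delta$ of $\varphi^{i\tau}x$. By Lemma \ref{gap} its size is less than $r$.

Otherwise all interior vertices lie on the same side of column $i$. The first and last of them are then $(i',j)$ and $(i',j')$ for the same $i' = i\pm1$, and induction applies to the part of the path between these two. This proves the claim.

If a component of $E$ met a column in an infinite set, the claim would give a half-orbit of $y$ with size at most $r$. For almost every $y$ all half-orbits are dense in $S$, which has size greater than $2r$. So this does not happen.
\end{proof}

\section{Divergence along Thin Sets}
\label{divergence}
This section contains the ergodic theory needed for the proof. One may think of the functions $P$ and $Q$ below as a random flow along the edges of $\mathbb{Z}^2$, and of $F$ as its divergence. We do not assume that $P$ and $Q$ are integrable.

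\begin{theorem}[Mean Divergence]
\label{meandivergence}
Let $T_1,T_2$ be commuting invertible measure preserving transformations of a finite measure space. Let $B$ be a measurable set such that for almost every $\omega$ the set
\[E(\omega) = \{(i,j): T_1^iT_2^j\omega \in B\}\]
is thin. Let $P,Q$ be measurable real functions, with $P = 0$ outside $B\cap T_1B$ and $Q = 0$ outside $B\cap T_2B$. If
\[F = (P\circ T_1 - P) - (Q\circ T_2 - Q)\]
is integrable, then its integral is zero.
\end{theorem}
\begin{proof}
For $\omega \in B$ let $C(\omega)$ be the component of $(0,0)$ in $E(\omega)$, and let $J(\omega)$ be the finite set of $j$ with $(0,j) \in C(\omega)$. Define
\[A = \{\omega \in B: \min J(\omega) = 0\}.\]
The sets $T_2^j\{\omega \in A: j \in J(\omega)\}$ for $j \ge 0$ partition $B$, and $F$ vanishes outside $B$. Hence the function
\[\overline{F}(\omega) = \sum_{j \in J(\omega)}F(T_2^j\omega)\]
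is integrable on $A$ and has the same integral as $F$.

If $Q(T_2^j\omega) \neq 0$ then $(0,j-1)$ and $(0,j)$ are in the same component of $E(\omega)$. So the terms involving $Q$ cancel in this sum, and $\overline{F} = P_+ - P_-$ where
\[P_+(\omega) = \sum_{j \in J(\omega)}P(T_1T_2^j\omega),\qquad P_-(\omega) = \sum_{j \in J(\omega)}P(T_2^j\omega).\]

Let $A_\pm$ be the set of $\omega \in A$ such that $C(\omega)$ meets column $\pm1$. Then $P_\pm$ vanishes outside $A_\pm$. For $\omega \in A_+$ put $T\omega = T_1T_2^k\omega$, where $(1,k)$ is the lowest point of $C(\omega)$ in column $1$. The same construction with column $-1$ gives an inverse, so $T$ is a bijection from $A_+$ to $A_-$. It preserves the measure because it agrees with some $T_1T_2^k$ on each piece of a countable partition.

If $P(T_1T_2^j\omega) \neq 0$ then $(0,j)$ and $(1,j)$ are in the same component of $E(\omega)$. It follows that $P_+ = P_-\circ T$ on $A_+$.

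Now let $f_n(s) = \max(-n,\min(s,n))$. By the above,
\[\int_A\big(f_n(P_+) - f_n(P_-)\big) = 0\quad\text{for all }n.\]
The integrand converges to $\overline{F}$, and is bounded in absolute value by $|\overline{F}|$ because $f_n$ is $1$-Lipschitz. The conclusion follows by dominated convergence.
\end{proof}

\begin{observation}
\label{tree}
Thinness cannot be omitted. The uniform spanning tree of $\mathbb{Z}^2$ has one end \cite{Pem}. Orient its edges towards this end, and let each edge carry the number of vertices behind it. This invariant random flow has divergence $1$ at every vertex.
\end{observation}

\section{A Stokes Theorem for Pairs of Orbits}
\label{stokes}
We can now show that exact forms on $M^{(2)}$ contribute nothing, however wild their primitives are near the diagonal.

\begin{theorem}[Stokes Theorem]
\label{stokestheorem}
Let $\mu,\nu$ be invariant measures with no common periodic orbit, with $\nu$ regular. Let $\beta$ be a smooth $1$-form on $M^{(2)}$. If $(\dd\beta)^X$ is $\mu\otimes\nu$-integrable then its integral is zero.
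\end{theorem}
\begin{proof}
By Fubini's theorem almost every ergodic component of $\nu$ satisfies the same hypotheses, so we may assume $\nu$ is ergodic. If it is concentrated on a rest point then the integrand vanishes. Otherwise $\nu(Z) = 0$, and we take $\delta$ and $\tau$ as in section \ref{encounters}.

Since $X_1$ and $X_2$ commute,
\[(\dd\beta)^X = X_1\big(\beta(X_2)\big) - X_2\big(\beta(X_1)\big).\]
If $\beta$ vanishes near $\Delta$ then both terms integrate to zero by invariance of the measures. Using a cutoff function we may therefore assume that $\beta$ is supported in $\{d < \delta\}$.

For almost every $(x,y)$ the two orbits are disjoint, so $(\varphi^sx,\varphi^ty) \in M^{(2)}$ for all $s$ and $t$. On the set of such pairs define $T_1(x,y) = (\varphi^\tau x,y)$, $T_2(x,y) = (x,\varphi^\tau y)$, and
\[P(x,y) = \int_0^\tau\beta(X_2)(x,\varphi^ty)\,\dd t,\qquad Q(x,y) = \int_0^\tau\beta(X_1)(\varphi^sx,y)\,\dd s.\]
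The function $F$ of Theorem \ref{meandivergence} is then
\[F(x,y) = \int_0^\tau\!\!\int_0^\tau(\dd\beta)^X(\varphi^sx,\varphi^ty)\,\dd s\,\dd t.\]
It is integrable, and its integral is $\tau^2$ times that of $(\dd\beta)^X$.

Let $B = \{d < 3\delta\}$. If $P(x,y) \neq 0$ then $d(x,\varphi^ty) < \delta$ for some $t \in [0,\tau]$, so both $(x,y)$ and $(\varphi^{-\tau}x,y)$ lie in $B$. Thus $P$ vanishes outside $B\cap T_1B$, and likewise $Q$ vanishes outside $B\cap T_2B$. The sets $E(x,y)$ are almost surely thin by Lemma \ref{thin}. Theorem \ref{meandivergence} gives the conclusion.
\end{proof}

\section{Transporting a Gauss Form}
\label{transport}
In this section $X,Y,h$ and $K$ are as in Theorem \ref{maintheorem}, and $H = h\times h$. One cannot pull back a form by $H$. However, $h$ is differentiable along the orbits in $K$, and this will let us imitate the pull back by a smooth linking form.

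\begin{lemma}
\label{smoothing}
There are smooth maps $g_n:M \to N$ such that $g_n \to h$ uniformly on $M$, and $Dg_n(X) \to Y\circ h$ uniformly on $K$.
\end{lemma}
\begin{proof}
Embed $N$ in a Euclidean space. Given $s > 0$, choose a smooth map $f$ from $M$ to this space with $|f-h| \le s^2$, and set
\[f_s = \frac1s\int_0^sf\circ\varphi^t\,\dd t.\]
This map is $C^1$ and converges uniformly to $h$ as $s \to 0$. Its derivative $Xf_s = (f\circ\varphi^s-f)/s$ differs on $K$ by at most $2s$ from $(\psi^s\circ h-h)/s$, which converges uniformly to $Y\circ h$. It remains to approximate $f_s$ in the $C^1$ topology by a smooth map, and to compose with a smooth retraction of a tubular neighborhood onto $N$.
\end{proof}

\begin{lemma}
\label{imitation}
For each Gauss form $\Omega'$ on $N^{(2)}$ and each $\epsilon > 0$ there is a linking form $\widetilde{\Omega}$ on $M^{(2)}$ such that
\[|\widetilde{\Omega}^X - \Omega'^{\,Y}\circ H| < \epsilon\quad\text{on }(K\times K)\setminus\Delta.\]
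\end{lemma}
\begin{proof}
Write $\Omega' = \chi\,u^*\sigma+\Omega_0$, where $R,u,\chi$ now refer to $N$, and let $D$ be the split form extending $\dd\Omega'$. Note that $D = \dd\Omega_0$ where $d < 2R$. Put $G_n = g_n\times g_n$ and $e(x,y) = d(hx,hy)$.

On $W = \{0 < e < 7R/2\}$ consider the continuous map $w = u\circ H$. At points of $K\times K$ it has derivatives $X_iw = (Y_iu)\circ H$ for $i = 1,2$.

Choose a locally finite smooth partition of unity $\{\theta_k\}_{k \ge 0}$ on $M^{(2)}$, with compact supports, such that $\theta_0 = 1$ on the compact set $\{e \ge R\}$. For each $k$ the maps $u\circ G_n$ are eventually defined on $W\cap\supp\theta_k$ and converge there uniformly to $w$. Their derivatives along $X_1$ and $X_2$ converge uniformly on the part of this set in $K\times K$. For large integers $n_k$ define on $W$
\[\tilde{v} = \sum_k\theta_k\cdot(u\circ G_{n_k}),\qquad\text{so that}\qquad\tilde{v}-w = \sum_k\theta_k\cdot(u\circ G_{n_k}-w).\]
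By taking each $n_k$ large enough we obtain $|\tilde{v}-w| < 1/2$ on $W$. We can also make $\tilde{v}-w$ and its derivatives along $X_1$ and $X_2$ smaller, on $W\cap(K\times K)$, than any given positive continuous function on $M^{(2)}$. Hence we may arrange that the smooth map $\tilde{u} = \tilde{v}/|\tilde{v}|$ satisfies
\[|(\tilde{u}^*\sigma)^X - (u^*\sigma)^Y\circ H| < \epsilon/2\quad\text{on }W\cap(K\times K).\]

Increasing $n_0$ if necessary, the map $G = G_{n_0}$ also satisfies:
\begin{itemize}
\item $|d\circ G-e| < R/4$ on $M\times M$.
\item $|(G^*\Omega_0)^X-\Omega_0^Y\circ H| < \epsilon/2$ on $K\times K$.
\item $|(G^*\Omega')^X-\Omega'^{\,Y}\circ H| < \epsilon$ on $(K\times K)\cap\{e \ge R\}$.
\end{itemize}

We define
\[\widetilde{\Omega} = (\chi\circ G)\,\tilde{u}^*\sigma+G^*\Omega_0.\]
The first term vanishes where $e \ge 13R/4$, so it extends by zero to a smooth form on $M^{(2)}$.

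Where $e > R$ one has $\widetilde{\Omega} = G^*\Omega'$. Where $e < 7R/4$ one has $\chi\circ G = \chi\circ H = 1$, so that $\widetilde{\Omega} = \tilde{u}^*\sigma+G^*\Omega_0$. On each of these two open sets the required estimate holds, and $\dd\widetilde{\Omega} = G^*D$. This form is split because $G$ is a product map.

Finally, the integral of $\widetilde{\Omega}$ over $\{x\}\times\partial B(x,s)$ tends, as $s \to 0$, to the degree of $\tilde{u}$ on these spheres. This equals the degree of $w$, which is $1$ because $h$ preserves orientation.
\end{proof}

\section{Proof of the Main Theorem}
\label{proof}
We will now prove Theorem \ref{maintheorem}.

\begin{proof}
The measures $h_*\mu$ and $h_*\nu$ are invariant and have no common periodic orbit. They are null-homologous because, for every closed $1$-form $a$ on $N$, Lemma \ref{smoothing} gives
\[\int a(Y)\,\dd h_*\mu = \lim_{n \to +\infty}\int(g_n^*a)(X)\,\dd\mu = 0,\]
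and likewise for $\nu$.

Let $\Omega$ and $\Omega'$ be Gauss forms for $M$ and $N$. Given $\epsilon > 0$ take $\widetilde{\Omega}$ from Lemma \ref{imitation}, and use Lemma \ref{comparison} to write
\[\widetilde{\Omega}-\Omega = \dd\beta+\Xi.\]

Let $\lambda$ be any regular invariant measure supported in $K$ that has no periodic orbit in common with $\mu$. By Proposition \ref{bound} the functions $\Omega^X$ and $\Omega'^{\,Y}\circ H$ are $\mu\otimes\lambda$-integrable. Hence so are $\widetilde{\Omega}^X$ and $(\dd\beta)^X$. By Theorem \ref{stokestheorem} the integral of the latter is zero, and therefore
\begin{equation}
\label{keyinequality}
\left|\int\big(\Omega'^{\,Y}\circ H-\Omega^X-\Xi^X\big)\,\dd(\mu\otimes\lambda)\right| \le \epsilon\,\mu(M)\lambda(M).
\end{equation}

Take $\lambda = \nu$. The term $\Xi^X$ contributes nothing by Lemma \ref{smooth}, so
\[|\lk_Y(h_*\mu,h_*\nu)-\lk_X(\mu,\nu)| \le \epsilon\,\mu(M)\nu(M).\]
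Since $\epsilon$ is arbitrary the theorem follows.
\end{proof}

\section{Helicity and Typical Orbits}
\label{consequences}
\subsection{Helicity}
We first deduce Corollary \ref{helicity}.

\begin{proof}
At a zero of a divergence-free field the three eigenvalues add up to zero. If two of them are purely imaginary then the third vanishes. So a non-degenerate zero is hyperbolic, and if all zeros are non-degenerate then the volume is regular.

No periodic orbit has positive volume, so Theorem \ref{maintheorem} gives $\lk_X(\vol,\vol) = \lk_Y(\vol,\vol)$. It remains to recall why this number is the helicity (see \cite{Arn} and \cite{Vog}). Universal signs play no role and will be ignored.

Let $\omega = \iota_X\vol = \dd\alpha$ with $\alpha$ of class $C^1$, and let $\Omega$ be a Gauss form. Then $\lk_X(\vol,\vol)$ is the integral of
\[\Omega\wedge\pr_1^*\omega\wedge\pr_2^*\omega = \dd(\Omega\wedge\pr_1^*\alpha\wedge\pr_2^*\omega) - \dd\Omega\wedge\pr_1^*\alpha\wedge\pr_2^*\omega.\]
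The last term integrates to zero because $\dd\Omega$ is split and $\omega$ is exact. The integral of the other term over $\{d \ge s\}$ is a boundary integral over a bundle of small spheres, and it tends to $\int_M\alpha\wedge\omega$ as $s \to 0$.
\end{proof}

\subsection{Individual pairs of orbits}
When the limit exists, the asymptotic linking number of the orbits of $x$ and $y$ is
\[\ell_X(x,y) = \lim_{T \to +\infty}\frac{1}{T^2}\int_0^T\!\!\int_0^T\Omega^X(\varphi^sx,\varphi^ty)\,\dd s\,\dd t.\]
The following statement has the two features listed in the introduction.

\begin{corollary}
In the setting of Theorem \ref{maintheorem}, suppose $M$ is a rational homology sphere. Then for $\mu\otimes\nu$-almost every $(x,y) \in M^{(2)}$ both $\ell_X(x,y)$ and $\ell_Y(hx,hy)$ exist, and they are equal.
\end{corollary}
\begin{proof}
Almost every pair $\mu',\nu'$ of ergodic components satisfies the hypotheses of Theorem \ref{maintheorem}. The action of $\mathbb{R}^2$ is ergodic for $\mu'\otimes\nu'$. By Wiener's ergodic theorem (see \cite[Chapter 6]{Kre}) the two limits exist almost everywhere for this measure, and equal $\lk_X(\mu',\nu')$ and $\lk_Y(h_*\mu',h_*\nu')$ respectively.
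\end{proof}

\subsection{Orbit equivalences}
If there are no rest points then the time parametrization need not be preserved.

\begin{corollary}
Suppose $X$ has no zeros and $h:M \to N$ is an orientation preserving homeomorphism taking oriented orbits of $X$ to oriented orbits of $Y$. Let $\mu,\nu$ be null-homologous invariant measures with no common periodic orbit, and let $\mu',\nu'$ be the invariant measures of $Y$ whose transverse measures correspond to theirs under $h$. Then $\lk_Y(\mu',\nu') = \lk_X(\mu,\nu)$.
\end{corollary}
\begin{proof}
Write $h(\varphi^tx) = \psi^{a(x,t)}h(x)$, where $a$ is a continuous cocycle, strictly increasing in $t$. Let $b(x,t) = \int_t^{t+1}a(x,s)\,\dd s$ and $h_1(x) = \psi^{b(x,0)}h(x)$. Then $h_1(\varphi^tx) = \psi^{b(x,t)}h(x)$. So $h_1$ maps each orbit bijectively onto its image under $h$, and is a homeomorphism homotopic to $h$.

Its derivative along $X$ is $\kappa\cdot(Y\circ h_1)$, where $\kappa(x) = a(x,1)$ is continuous and positive. One has $\mu' = (h_1)_*(\kappa\mu)$ and $\nu' = (h_1)_*(\kappa\nu)$. Sections \ref{transport} and \ref{proof} now apply to $h_1$, with $Y\circ h$ replaced by $\kappa\cdot(Y\circ h_1)$ and with $\Omega'^{\,Y}\circ H$ multiplied by $\kappa(x)\kappa(y)$.
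\end{proof}

\section{Non-Isolated Rest Points}
\label{nonisolated}
Inequality (\ref{keyinequality}) passes to limits of regular measures. This is a consequence of the following continuity property (compare with \cite{CI}).

\begin{lemma}
\label{continuity}
Let $\Omega$ be a Gauss form and $\mu$ an invariant measure giving no mass to any periodic orbit. If invariant probability measures $\lambda_n$ converge weakly to $\lambda$, and $\lambda(Z) = 0$, then
\[\int\Omega^X\,\dd(\mu\otimes\lambda_n) \to \int\Omega^X\,\dd(\mu\otimes\lambda).\]
\end{lemma}
\begin{proof}
Let $A_s$ be the closed set of pairs $(x,y)$ such that $d(x,\varphi^ty) \le s$ for some $t \in [0,1]$. By invariance and Proposition \ref{bound},
\[\int_{\{d \le s\}}|\Omega^X|\,\dd(\mu\otimes\lambda_n) \le c\,(\mu\otimes\lambda_n)(A_s),\]
and the same holds for $\lambda$. The upper limit of the right side is at most $c\,(\mu\otimes\lambda)(A_s)$, which tends to $c\,(\mu\otimes\lambda)(A_0) = 0$ as $s \to 0$. Since $\Omega^X$ is continuous away from $\Delta$ the lemma follows.
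\end{proof}

We will use the following theorem of Li, Liang and Liu \cite{LLL}: for a $C^{1+\alpha}$ vector field on a closed manifold, every hyperbolic ergodic probability measure that is not concentrated on a rest point is a weak limit of measures carried by periodic orbits. Here hyperbolic means that the only zero Lyapunov exponent is that of the flow direction.

\begin{theorem}
\label{exponents}
Let $X$ and $Y$ be exact divergence-free $C^1$ vector fields whose flows are conjugate by a homeomorphism preserving volume and orientation. Suppose that $X$ is $C^{1+\alpha}$, and that almost every ergodic component of the volume is regular or has a positive Lyapunov exponent. Then $\mathcal{H}(X) = \mathcal{H}(Y)$.
\end{theorem}
\begin{proof}
Follow section \ref{proof} with $K = M$ and $\mu = \vol$. Inequality (\ref{keyinequality}) holds for every regular component $\lambda$ of the volume, and for every measure carried by a periodic orbit.

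Let $\lambda$ be a non-regular component with a positive exponent. It is not concentrated on a rest point, so $\lambda(Z) = 0$. Its exponents add up to zero and one of them vanishes, so it is hyperbolic and hence a limit of periodic measures. Applying Lemma \ref{continuity} to both $X$ and $Y$ shows that (\ref{keyinequality}) holds for $\lambda$.

Integrating over the ergodic decomposition gives (\ref{keyinequality}) for $\lambda = \vol$, and we conclude as before.
\end{proof}

For smooth fields, then, the invariance of helicity remains open only when a set of positive volume consists of orbits with zero Lyapunov exponents whose closures contain a non-isolated set of rest points. In that situation there may be almost closed orbit segments of every size, so Lemma \ref{gap} is not available. In view of Observation \ref{tree} some further idea seems to be needed.

\section{Examples}
\label{examples}
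We list some flows with rest points to which the results apply.
\begin{itemize}
\item By transversality, the fields with only non-degenerate zeros are open and dense among exact divergence-free fields, in every $C^r$ topology with $r \ge 1$. Corollary \ref{helicity} applies to all of them.
\item A normally hyperbolic closed curve of zeros is an isolated invariant set, so such curves are also allowed.
\item Suppose $X$ has a continuous first integral, and $Z$ is contained in finitely many of its level sets, each of zero volume. Then almost every ergodic component of the volume has support disjoint from $Z$, so the volume is regular however degenerate the zeros are. This covers real analytic steady solutions of Euler's equations with non-constant Bernoulli function, since the zeros of the field are critical points of this function.
\item Theorem \ref{maintheorem} does not require an invariant volume, and the conjugacy need only hold on $K$. For instance, it applies to any two invariant measures with no common periodic orbit on an attractor in $S^3$ whose rest points are hyperbolic, such as a Lorenz attractor.
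\end{itemize}

\appendix
\addcontentsline{toc}{section}{Appendix: Integrability of Gauss Forms}
\section*{Appendix: Integrability of Gauss Forms}
We prove Proposition \ref{bound}. The argument uses the classical fact that the total angle through which a curve moves, as seen from a point, is at most $\pi$ plus its total curvature.

\begin{proof}
The function $\Omega_0^X$ is bounded, and there is nothing to prove if $y \in Z$. So it suffices to consider $\chi\,(u^*\sigma)^X$ with $y \notin Z$.

The map $(X_1+X_2)v$ is $C^1$ and vanishes on $\Delta$, so it is bounded by a constant times $|v|$ where $d \le 3R$. Hence $(X_1+X_2)u$ is bounded there, and for some constant $c_1$
\[|(u^*\sigma)^X| = |u^*\sigma(X_1+X_2,X_2)| \le c_1|X_2u|.\]

Divide $[0,1]$ into a fixed number of intervals, during each of which every point moves less than $R/2$. Let $I$ be one of them during which $\varphi^ty$ comes within $3R$ of $x$. On $I$ the curve $z(t) = v(x,\varphi^ty)$ does not vanish, and it is a non-constant integral curve of the expression of $X$ in the chart $v(x,\cdot)$. Hence $z' \neq 0$ and $|z''| \le c_2|z'|$, with $c_2$ independent of $x$ and $y$.

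Let $p = z/|z|$ and $q = z'/|z'|$, and let $\theta \in [0,\pi]$ be the angle between them, which is a Lipschitz function of $t$. One has
\[p'\cdot q = |p'|\sin\theta,\qquad|p\cdot q'| \le c_2\sin\theta.\]
Differentiating $\cos\theta = p\cdot q$ gives $\theta' \le c_2-|p'|$ wherever $0 < \theta < \pi$. On the set where $\theta$ is $0$ or $\pi$ one has $p' = 0$, and $\theta' = 0$ almost everywhere, so the inequality holds almost everywhere on $I$. Therefore
\[\int_I|X_2u|(x,\varphi^ty)\,\dd t = \int_I|p'|\,\dd t \le \pi+c_2,\]
which proves the bound. Integrability follows from the invariance of $\nu$ and Tonelli's theorem.
\end{proof}

\end{document}
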